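\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\ms}{\mathbb{S}^{N-1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title[The $p$-Laplace system in non-smooth domains]{Harnack inequality and global H\"older continuity for the $p$-Laplace system in non-smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study vector-valued weak solutions of the $p$-Laplace system with $p\geq2.$ In dimensions $n\leq10$ we show that the Harnack inequality and the strong maximum principle hold for almost every one-dimensional projection of a solution.

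We deduce that, for every $p\geq2,$ the solution of the Dirichlet problem is H\"older continuous up to the boundary in two situations: for H\"older data in domains with uniformly $p$-thick complement if $n\leq6,$ and for Lipschitz data in Lipschitz domains if $n\leq7.$ In higher dimensions the three results hold in explicit ranges of exponents, which contain $p\geq n-4,$ $p\geq n-1$ and $p\geq n-2,$ respectively.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to prove continuity up to the boundary for vector-valued $p$-harmonic maps in domains which are neither smooth, nor flat, nor convex. We consider the weak solution $u\colon\Omega\to\mr^N,$ $N\geq2,$ of the Dirichlet problem
\begin{equation}\label{1}
\begin{cases}
\dv\big(|Du|^{p-2}Du\big)=0 & \textrm{in}\ \Omega,\\
u=g & \textrm{on}\ \partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\mr^n$ is a bounded domain, $p\geq2$ and $g$ is H\"older continuous. Our basic requirement on $\Omega$ is that its complement be \textit{uniformly $p$-thick} (see \eqref{thick} below). Lipschitz domains have this property, and so do all domains with exterior corkscrews.

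For a \textit{single equation} the picture is complete. The Harnack inequality is due to Serrin \cite{Se}. Maz'ya \cite{Ma} and Gariepy and Ziemer \cite{GZ} proved that a condition of Wiener type suffices for continuity at a boundary point, and Kilpel\"ainen and Mal\'y \cite{KM} proved that it is necessary. In particular, thickness of the complement gives global H\"older continuity (cf. \cite[Chapter~6]{HKM}).

For the \textit{system}, interior $C^{1,\alpha}$-regularity was established by Uhlenbeck \cite{U}. Boundary estimates in regular domains were obtained by Chen and DiBenedetto \cite{CD}, by Breit, Cianchi, Diening and Schwarzacher \cite{BCDS} and, very recently, by Guan, Wang and Zhou \cite{GWZ}, while Cianchi and Maz'ya \cite{CM} covered also convex domains. These works use flatness or convexity of $\partial\Omega$ in an essential way. In rougher domains, the arguments that we know from the literature give continuity through an embedding theorem, and so they require $p$ to be close to $n.$ The higher integrability of the gradient, as proved by Kilpel\"ainen and Koskela \cite{KK}, applies to thick complements when $p>n-\varepsilon,$ with a small $\varepsilon$ depending on $\Omega.$ The translation method of Savar\'e \cite{Sa} applies to Lipschitz domains when $p>n-1.$ To our knowledge, the literature does not decide whether solutions of \eqref{1} are continuous up to the boundary for every $p>2,$ even for smooth $g$ in Lipschitz domains of $\mr^4,$ or in domains of $\mr^3$ with thick complement.

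The difficulty is visible already in the interior. For a unit vector $\xi\in\mr^N,$ the \textit{projection} $v=\xi\cdot u$ solves the linear equation $\dv(|Du|^{p-2}Dv)=0.$ This gives the weak maximum principle, known in this context as the convex hull property (cf. \cite{BF}). Boundary continuity calls for a quantitative \textit{strong} maximum principle, however, and the weight $|Du|^{p-2}$ is not known to be doubling. One may instead view $v$ as a solution of a scalar $p$-Laplace equation with the unbounded coefficient $K_\xi^{p-2},$ where
\begin{equation}\label{K}
K_\xi:=\frac{|Du|}{|D(\xi\cdot u)|}.
\end{equation}
The theory of non-uniformly elliptic equations, developed by Trudinger \cite{Tr} and sharpened by Bella and Sch\"affner \cite{BS}, asks for a degree of integrability of such a coefficient which grows with the dimension. Averaging in $\xi$ provides only $K_\xi\in L^s$ with $s<1.$

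Our first result (Theorem~\ref{thm1}) says that \textit{any} positive degree of integrability of $K_\xi$ is enough for the Harnack inequality, provided $(n-2)(p-2)\leq p^2.$ This covers all $p\geq2$ when $n\leq10.$ The strong maximum principle then holds for $\xi\cdot u$ for all directions $\xi$ outside a set of Hausdorff dimension at most $N-2$ (Corollary~\ref{crl1}). The estimate behind this theorem leads to \textit{H\"older continuity up to the boundary} for all $p\geq2,$ in domains with thick complement when $n\leq6$ (Theorem~\ref{thm2}) and in Lipschitz domains when $n\leq7$ (Theorem~\ref{thm3}). In higher dimensions we get explicit ranges of $p$ which do not depend on the domain.

Let us say what is not proved here. We do not cover all exponents in high dimensions, nor the case $p<2.$ We do not obtain the Wiener criterion, and we do not know whether exceptional directions for the strong maximum principle really occur.

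The paper has the following structure. Section~\ref{sec2} contains the hypotheses and the statements. In Section~\ref{sec3} we list some known tools and prove the pointwise inequality on which everything else rests, Lemma~\ref{lemX}. It combines the Bochner identity for $|Du|$ with the equation for a positive function $w=h-\xi\cdot u.$ The quotient $|Du|/w$ is familiar from the gradient estimates of Cheng and Yau \cite{CY}, of Choi \cite{Ch} for harmonic maps, and of Wang and Zhang \cite{WZ} for scalar $p$-harmonic functions. In our case its numerator and its denominator are governed by \textit{different} elliptic operators, and this is the source of the restriction on $n$ and $p.$ In Section~\ref{sec4} we derive an integral bound for $|Du|/w$ and the Harnack inequality. Section~\ref{sec5} deals with the boundary. There we count the Whitney balls on which $u$ is far from its boundary values, and we choose $\xi$ so that the bounds of Section~\ref{sec4} can be summed over these balls. A De~Giorgi iteration with a weight depending on the solution, run with radial cut-off functions as in \cite{BS}, then lowers the supremum of $\xi\cdot u$ for most $\xi.$ This forces the oscillation of $u$ to decay.

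\section{Hypotheses and Main Results}\label{sec2}

We write $B_\rho(x)$ for the open ball with center $x$ and radius $\rho,$ and we set $B_\rho=B_\rho(0),$ $S_\rho=\partial B_\rho.$ If $B$ is a ball, $tB$ is the concentric ball with $t$ times the radius. Lebesgue measure is denoted by $|\cdot|,$ surface measure on $S_\rho$ by $\mathcal{H}^{n-1},$ and the rotation invariant probability measure on the unit sphere $\ms\subset\mr^N$ by $\omega.$ Matrices carry the Frobenius norm, and $d(x):=\mathrm{dist}(x,\mr^n\setminus\Omega).$

A map $u\in W^{1,p}_{\mathrm{loc}}(\Omega;\mr^N)$ is \textit{$p$-harmonic} if
\begin{equation}\label{weak}
\int_\Omega|Du|^{p-2}Du:D\varphi\;dx=0
\end{equation}
for all $\varphi\in C^\infty_0(\Omega;\mr^N).$ For such a map we define $K_\xi(x)\in[1,\infty]$ by \eqref{K} where $Du(x)\neq0,$ and we put $K_\xi(x)=1$ elsewhere. If $2B\subset\Omega$ and $s\in(0,1),$ we set
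$$
\Theta_s(\xi;B):=\left(\frac{1}{|2B|}\int_{2B}K_\xi^s\;dx\right)^{1/s}\in[1,\infty].
$$

Our interior results require
\begin{equation}\label{H}
p\geq2,\qquad (n-2)(p-2)\leq p^2.
\end{equation}
Since $p^2-8(p-2)=(p-4)^2,$ this is true for all $p\geq2$ if $n\leq10.$ It is also true whenever $p\geq\max\{2,n-4\}.$

\begin{theorem}\label{thm1}
Assume \eqref{H}. Let $u$ be $p$-harmonic in $\Omega,$ let $2B\subset\Omega$ and $s\in(0,1).$ Then
\begin{equation}\label{mean}
\int_{\ms}\Theta_s(\xi;B)^s\;d\omega(\xi)\leq C(N,s).
\end{equation}
If $\Theta_s(\xi;B)<\infty,$ and if $h\in\mr$ is such that $w=h-\xi\cdot u\geq0$ in $2B,$ then
\begin{equation}\label{harnack}
\sup_B w\leq e^{C\Theta_s(\xi;B)}\,\inf_B w,\qquad C=C(n,p,s).
\end{equation}
\end{theorem}

As $s$ may be arbitrarily small, the exceptional directions form a very thin set.

\begin{corollary}\label{crl1}
Assume \eqref{H} and let $u$ be $p$-harmonic in the domain $\Omega.$ There is a set $Z\subset\ms$ of Hausdorff dimension at most $N-2$ such that, for $\xi\notin Z,$ the function $\xi\cdot u$ is constant if it attains its supremum in $\Omega.$
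\end{corollary}

We turn to the Dirichlet problem. Let $g\in W^{1,p}_{\mathrm{loc}}(\mr^n;\mr^N)$ be bounded and continuous. The \textit{weak solution} of \eqref{1} is the $p$-harmonic map $u$ with $u-g\in W^{1,p}_0(\Omega;\mr^N).$ It satisfies \eqref{weak} for all $\varphi\in W^{1,p}_0(\Omega;\mr^N).$ We always take the representative which is continuous in $\Omega,$ and we \textit{extend it by $g$} to $\mr^n\setminus\Omega.$ Thus $u\in W^{1,p}_{\mathrm{loc}}(\mr^n;\mr^N).$

For a compact subset $E$ of a ball $B,$ the capacity $\mathrm{Cap}_p(E,B)$ is the infimum of $\int|D\varphi|^p\,dx$ over all $\varphi\in C^\infty_0(B)$ with $\varphi\geq1$ on $E.$ The complement of $\Omega$ is \textit{uniformly $p$-thick} if there is a constant $A_\Omega>0$ such that
\begin{equation}\label{thick}
\mathrm{Cap}_p\big(\overline{B}_\rho(x)\setminus\Omega,B_{2\rho}(x)\big)\geq A_\Omega\,\rho^{n-p}\qquad\forall x\in\mr^n\setminus\Omega,\ \forall\rho>0.
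\end{equation}
As $\Omega$ is bounded, it is enough to have this for small $\rho,$ at the cost of changing $A_\Omega.$

If $p=2$ the system decouples and the scalar theory applies. If $p>n$ then $u$ is H\"older continuous by the Sobolev embedding. We therefore restrict ourselves to $2<p\leq n.$

\begin{theorem}\label{thm2}
Let $2<p\leq n$ and
\begin{equation}\label{R1}
(n-p)(p-2)<p+\frac{2}{n-2}.
\end{equation}
Assume \eqref{thick} and let $g\in W^{1,p}_{\mathrm{loc}}\cap C^{0,\beta}(\mr^n;\mr^N),$ $\beta\in(0,1].$ Then the weak solution of \eqref{1} satisfies
\begin{equation}\label{holder}
|u(x)-u(y)|\leq C\,\|g\|_{C^{0,\beta}(\mr^n)}\,|x-y|^\alpha\qquad\forall x,y\in\overline\Omega,
\end{equation}
where $\alpha\in(0,1)$ and $C$ depend only on $n,$ $N,$ $p,$ $\beta$ and $A_\Omega.$
\end{theorem}

In Lipschitz domains we gain one dimension. No smallness of the Lipschitz constant is needed.

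\begin{theorem}\label{thm3}
Let $2<p\leq n$ and
\begin{equation}\label{R2}
(n-1-p)(p-2)<p+\frac{2}{n-2}.
\end{equation}
If $\Omega$ is a bounded Lipschitz domain and $g\in C^{0,1}(\mr^n;\mr^N),$ then \eqref{holder} holds with $\beta=1,$ and with $\alpha$ and $C$ depending only on $n,$ $N,$ $p$ and $\Omega.$
\end{theorem}

We have $(6-p)(p-2)-p=\frac14-\left(p-\frac72\right)^2\leq\frac14.$ Hence \eqref{R1} is no restriction when $n\leq6,$ and \eqref{R2} is no restriction when $n\leq7.$ In any dimension, \eqref{R1} holds for $p\geq n-1$ and \eqref{R2} holds for $p\geq n-2.$

\section{Auxiliary Results}\label{sec3}

\subsection{Basic tools}

We shall use four known results.

\begin{proposition}\label{Uh}
{\em (Interior regularity, see \cite{U})}
Let $p\geq2$ and let $u$ be $p$-harmonic in $\Omega.$ Then $u\in C^1(\Omega),$ $u$ is $C^\infty$ in the open set $\{Du\neq0\},$ and
$$
\sup_{B_\rho(x)}|Du|\leq\frac{C(n,N,p)}{\rho}\osc_{B_{2\rho}(x)}u\qquad\text{whenever}\ B_{2\rho}(x)\subset\Omega.
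$$
\end{proposition}

This is the $C^{1,\alpha}$-estimate of \cite{U}, combined with the Caccioppoli inequality and with the Schauder theory.

\begin{proposition}\label{HP}
{\em (Hardy and boundary Poincar\'e inequalities, see \cite{Le} and \cite[Lemma~3.1]{KK})}
Assume \eqref{thick} with $1<p\leq n,$ and let $v\in W^{1,p}_0(\Omega)$ be extended by zero. Then, for all $x_0\in\partial\Omega$ and $\rho>0,$
$$
\int_\Omega\frac{|v|^p}{d^p}\;dx\leq C\int_\Omega|Dv|^p\;dx,\qquad
\int_{B_\rho(x_0)}|v|^p\;dx\leq C\rho^p\int_{B_\rho(x_0)}|Dv|^p\;dx,
$$
with $C=C(n,p,A_\Omega).$
\end{proposition}

\begin{proposition}\label{Fr}
{\em (Frostman lemma, see \cite[Theorem~8.8]{Mat})}
A Borel set in $\mr^N$ of Hausdorff dimension greater than $t>0$ carries a probability measure $\mu$ such that $\mu(B_\rho(\xi))\leq\Lambda\rho^t$ for all $\xi$ and $\rho,$ with some constant $\Lambda.$
\end{proposition}

\begin{proposition}\label{Fast}
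{\em (Fast geometric convergence, see \cite[Chapter~II, Lemma~4.7]{LU})}
Suppose $0\leq Y_{i+1}\leq Cb^iY_i^{1+\varepsilon}$ for $i\geq0,$ where $C,b>1$ and $\varepsilon>0.$ If $0\leq Y_0\leq C^{-1/\varepsilon}b^{-1/\varepsilon^2},$ then $Y_i\to0.$
\end{proposition}

The next lemma supplies our test functions. For $M>0$ we set $\Phi_M(y):=(1-M/|y|)_+\,y.$ This map is Lipschitz continuous on $\mr^N,$ and
\begin{equation}\label{Phi}
Du:D\big(\Phi_M(u)\big)\geq(1-M/|u|)_+|Du|^2\qquad\text{a.e.}
\end{equation}

\begin{lemma}\label{lemT}
Let $u$ be the weak solution of \eqref{1}. Let $\Phi$ be a Lipschitz function on $\mr^N$ and $\eta$ a Lipschitz function with compact support in $\mr^n.$ If $\eta\,\Phi(g)\equiv0,$ then $\eta\,\Phi(u)\in W^{1,p}_0(\Omega).$ Moreover, $\sup|u|\leq\sup|g|.$
\end{lemma}

\begin{proof}
Let $\varphi_j\in C^\infty_0(\Omega;\mr^N)$ converge to $u-g$ in $W^{1,p}.$ The functions $\eta\,\Phi(g+\varphi_j)$ have compact support in $\Omega,$ are bounded in $W^{1,p}$ and converge to $\eta\,\Phi(u)$ in $L^p.$ This proves the first claim. For $M>\sup|g|$ we may thus test \eqref{weak} with $\Phi_M(u).$ By \eqref{Phi}, $Du=0$ a.e. on $\{|u|>M\}.$ So $(|u|-M)_+\in W^{1,p}_0(\Omega)$ has zero gradient and vanishes.
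\end{proof}

We average over directions in the way Kaufman \cite{Ka} did for the projection theorem.

\begin{lemma}\label{lemA}
Let $0<s<\delta\leq1,$ and let $\mu$ be a probability measure on $\ms$ with $\mu(B_\rho(\xi))\leq\Lambda\rho^{N-2+\delta}$ for all $\xi$ and $\rho.$ If $u$ is $p$-harmonic in $\Omega$ and $2B\subset\Omega,$ then
$$
\int_{\ms}\Theta_s(\xi;B)^s\;d\mu(\xi)\leq C(N,s,\delta,\Lambda).
$$
\end{lemma}

\begin{proof}
Fix $x$ with $Du(x)\neq0.$ The $N\times N$ matrix $Du\,Du^T$ is non-negative with trace $|Du|^2.$ If $e$ is a unit eigenvector for its largest eigenvalue, then $|D(\xi\cdot u)|^2\geq N^{-1}|Du|^2(\xi\cdot e)^2,$ that is, $K_\xi(x)\leq\sqrt N/|\xi\cdot e|.$ For $\rho\leq1$ the band $\{\xi\in\ms\colon|\xi\cdot e|\leq\rho\}$ is covered by $C\rho^{2-N}$ balls of radius $\rho,$ so its measure is at most $C\rho^\delta.$ Hence $\int K_\xi(x)^s\,d\mu(\xi)\leq C$ uniformly in $x,$ and the Fubini theorem gives the claim.
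\end{proof}

\subsection{A differential inequality}

In this subsection $n\geq3,$ $2\leq p\leq n$ and $u$ is $p$-harmonic. All computations take place in the open set $\{Du\neq0\},$ where $u$ is smooth. We set
$$
\sigma:=\frac{n-p}{n-1}\in[0,1),\qquad \ba:=D\log|Du|,\qquad P_{ij}:=\frac{D_iu\cdot D_ju}{|Du|^2},
$$
and
$$
A:=I+(p-2)P=(I-P)+(p-1)P.
$$
The matrix $P$ is symmetric and non-negative with trace $1,$ so $I-P$ is non-negative too. For $\mathbf{v}\in\mr^n$ we write $\mathbf{v}':=(I-P)^{1/2}\mathbf{v}$ and $\mathbf{v}'':=P^{1/2}\mathbf{v},$ so that $|\mathbf{v}|^2=|\mathbf{v}'|^2+|\mathbf{v}''|^2.$ The system reads
\begin{equation}\label{nondiv}
\Delta u^\beta=-(p-2)\,Du^\beta\cdot\ba,\qquad\beta=1,\ldots,N.
\end{equation}

We begin with a Bochner formula combined with a refined Kato inequality. Related pointwise inequalities can be found in \cite{BCDM,MM}.

\begin{lemma}\label{lemK}
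We have
$$
\dv(A\ba)\geq-\frac{\sigma^2}{2}|\ba'|^2-(p-1)(p-2+\sigma)|\ba''|^2.
$$
\end{lemma}

\begin{proof}
By \eqref{nondiv}, the vector field $\sum_\beta\big(D^2u^\beta Du^\beta-\Delta u^\beta Du^\beta\big)$ equals $|Du|^2A\ba.$ Its divergence is $|D^2u|^2-|\Delta u|^2,$ and $|\Delta u|^2=(p-2)^2|Du|^2|\ba''|^2.$ Therefore
\begin{equation}\label{boch}
\dv(A\ba)=\frac{|D^2u|^2}{|Du|^2}-2|\ba|^2-p(p-2)|\ba''|^2.
\end{equation}

Put $E^\beta=Du^\beta/|Du|$ and $X^\beta=D^2u^\beta/|Du|.$ Then
$$
\sum_\beta X^\beta E^\beta=\ba,\qquad\mathrm{tr}\,X^\beta=-(p-2)E^\beta\cdot\ba,\qquad\sum_\beta(E^\beta\cdot\ba)^2=|\ba''|^2.
$$
With $t:=1-\sigma=\frac{p-1}{n-1},$ consider the matrices
$$
Y^\beta:=\frac{1+t}{2}\big(E^\beta\otimes\ba+\ba\otimes E^\beta\big)-t\,(E^\beta\cdot\ba)\,I.
$$
Summing over $\beta,$ we find
\begin{align*}
X:Y&=(1+t)|\ba|^2+t(p-2)|\ba''|^2,\\
|Y|^2&=\frac{(1+t)^2}{2}\big(|\ba|^2+|\ba''|^2\big)+\big(nt^2-2t(1+t)\big)|\ba''|^2.
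\end{align*}
Since $(n-1)t=p-1,$ it follows that
$$
|X|^2\geq2X:Y-|Y|^2=\Big(2-\frac{\sigma^2}{2}\Big)|\ba'|^2+\big(1+t(p-1)\big)|\ba''|^2.
$$
We insert this in \eqref{boch} and note that $t(p-1)-1-p(p-2)=-(p-1)(p-2+\sigma).$
\end{proof}

Let now $w=h-\xi\cdot u$ be positive, with $\xi\in\ms$ and $h\in\mr,$ and define
$$
G:=\frac{|Du|}{w},\qquad\bb:=D\log w.
$$
Then $D\log G=\ba-\bb$ and $|\bb|=G/K_\xi\leq G.$

\begin{lemma}\label{lemX}
Assume in addition \eqref{H}. There exist $q>n-2,$ $\lambda>0$ and $c>0,$ depending only on $n$ and $p,$ such that
\begin{equation}\label{divX}
\dv\big(G^q(A\ba-\lambda\bb)\big)\geq c\,G^q\big(|\ba|^2+|\bb|^2\big)\qquad\text{in}\ \{Du\neq0\}.
\end{equation}
\end{lemma}

\begin{proof}
For $q>n-2$ set $\ell:=q-p+2>0$ and $\lambda:=q(p-1)/\ell.$ From \eqref{nondiv} we get $\dv\bb=-|\bb|^2-(p-2)\ba\cdot\bb.$ Hence
\begin{align*}
G^{-q}\dv\big(G^q(A\ba-\lambda\bb)\big)&=\dv(A\ba)-\lambda\dv\bb+q(\ba-\bb)\cdot(A\ba-\lambda\bb)\\
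&=\dv(A\ba)+qA\ba\cdot\ba-(qA+\lambda\ell I)\ba\cdot\bb+\lambda(q+1)|\bb|^2.
\end{align*}
We have $qA+\lambda\ell I=qp(I-P)+2q(p-1)P.$ By Lemma~\ref{lemK}, the last expression is at least $Q'+(p-1)Q'',$ where
\begin{align*}
Q'&=\Big(q-\frac{\sigma^2}{2}\Big)|\ba'|^2-qp\,\ba'\cdot\bb'+\frac{q(q+1)(p-1)}{\ell}|\bb'|^2,\\
Q''&=(\ell-\sigma)|\ba''|^2-2q\,\ba''\cdot\bb''+\frac{q(q+1)}{\ell}|\bb''|^2.
\end{align*}
It remains to choose $q$ so that both quadratic forms are positive definite.

The form $Q''$ is positive definite if $q\ell<(q+1)(\ell-\sigma).$ This is the same as $(q+1)(1-\sigma)>p-1,$ that is, $q>n-2.$

The form $Q'$ is positive definite if
\begin{equation}\label{Q'}
\ell p^2<4(p-1)(q+1)\Big(1-\frac{\sigma^2}{2q}\Big).
\end{equation}
At $q=n-2$ the left-hand side is $(n-p)p^2.$ The right-hand side is then strictly greater than $4(p-1)(n-2),$ because $\sigma<1$ and $n-1\leq2(n-2).$ Finally,
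$$
4(p-1)(n-2)-(n-p)p^2=(p-2)\big(p^2-(n-2)(p-2)\big)\geq0
$$
by \eqref{H}. So \eqref{Q'} holds at $q=n-2$ and, by continuity, for some $q>n-2.$
\end{proof}

\section{The Harnack Inequality}\label{sec4}

\subsection{Proof of Theorem~\ref{thm1}}

We first prove a bound for $|Du|/w.$ Its linear dependence on $\Theta_s$ will be needed at the boundary.

\begin{lemma}\label{lemG}
Assume \eqref{H}, $n\geq3$ and $p\leq n.$ Let $q$ be as in Lemma~\ref{lemX} and $q^*:=\frac{qn}{n-2}>n.$ Let $u$ be $p$-harmonic in $2B,$ where $B$ has radius $r,$ and let $w=h-\xi\cdot u>0$ in $2B.$ Then, for each $s\in(0,1),$
$$
\left(\frac{1}{|B|}\int_B\Big(\frac{|Du|}{w}\Big)^{q^*}dx\right)^{1/q^*}\leq C(n,p,s)\,\frac{\Theta_s(\xi;B)}{r}.
$$
\end{lemma}

\begin{proof}
We may assume $B=B_1$ and $\Theta:=\Theta_s(\xi;B)<\infty.$ The function $G$ is continuous in $B_2.$

\smallskip

\textit{Step 1: A Caccioppoli inequality.}
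Let $\eta\in C^\infty_0(B_2),$ and set $\psi:=\psi_\varepsilon(|Du|)$ with $\psi_\varepsilon(t)=\min\{1,(t/\varepsilon-1)_+\}.$ The Lipschitz function $\eta^2\psi$ has compact support in $\{Du\neq0\}.$ We multiply \eqref{divX} by it and integrate by parts, to get
\begin{align*}
c\int G^q\big(|\ba|^2+|\bb|^2\big)\eta^2\psi\;dx\leq&\ C\int G^q\big(|\ba|+|\bb|\big)|\eta||D\eta|\psi\;dx\\
&-\int\eta^2|Du|\,\psi_\varepsilon'(|Du|)\,G^q\big(A\ba\cdot\ba-\lambda\,\ba\cdot\bb\big)\;dx.
\end{align*}
Since $A\geq I,$ we have $A\ba\cdot\ba-\lambda\ba\cdot\bb\geq-\lambda^2G^2/4.$ Further, $0\leq t\psi_\varepsilon'(t)\leq2,$ and $G\leq2\varepsilon/w$ where $\psi_\varepsilon'(|Du|)\neq0.$ The last term, sign included, is therefore bounded above by a quantity which tends to zero with $\varepsilon.$ The Young inequality and monotone convergence give
$$
\int_{\{G>0\}}G^q\big(|\ba|^2+|\bb|^2\big)\eta^2\;dx\leq C\int G^q|D\eta|^2\;dx.
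$$
On $\{G>0\}$ we have $|DG^{q/2}|=\frac q2G^{q/2}|\ba-\bb|$ and $|\bb|=G/K_\xi.$ We apply the Sobolev inequality to the Lipschitz functions $\eta\,(G^{q/2}-\varepsilon)_+$ and let $\varepsilon\to0.$ For $1\leq\rho<\rho'\leq\frac32$ this yields
\begin{equation}\label{cacc}
\|G\|^q_{L^{q^*}(B_\rho)}+\int_{B_\rho}\frac{G^{q+2}}{K_\xi^2}\;dx\leq\frac{C}{(\rho'-\rho)^2}\int_{B_{\rho'}}G^q\;dx.
\end{equation}

\smallskip

\textit{Step 2: Absorption.}
Set $F:=G/\Theta,$ $y(\rho):=\int_{B_\rho}F^q\,dx$ and $Y:=(\rho'-\rho)^{-2}y(\rho').$ Let $q_0:=\frac{(q+2)s}{s+2},$ and note that $q_0<q$ because $q>1.$ By the H\"older inequality,
$$
\|G\|^{q+2}_{L^{q_0}(B_\rho)}\leq\left(\int_{B_2}K_\xi^s\;dx\right)^{2/s}\int_{B_\rho}\frac{G^{q+2}}{K_\xi^2}\;dx.
$$
Together with \eqref{cacc}, this gives
$$
\|F\|_{L^{q^*}(B_\rho)}\leq CY^{1/q},\qquad\|F\|_{L^{q_0}(B_\rho)}\leq CY^{1/(q+2)}.
$$
As $q_0<q<q^*,$ interpolation shows that $y(\rho)\leq CY^\mu$ with some $\mu=\mu(n,p,s)\in(0,1).$ With $\rho_j=\frac32-2^{-j-2}$ we obtain $y(\rho_j)\leq C4^jy(\rho_{j+1})^\mu,$ and so
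$$
y(5/4)\leq y(3/2)^{\mu^l}\prod_{j=0}^{l-1}\big(C4^j\big)^{\mu^j}\qquad\forall l\geq1.
$$
Since $y(3/2)$ is finite, letting $l\to\infty$ gives $y(5/4)\leq C.$ The claim follows from \eqref{cacc} with $\rho=1$ and $\rho'=5/4.$
\end{proof}

We can now prove the theorem. The bound \eqref{mean} is Lemma~\ref{lemA} with $\mu=\omega$ and $\delta=1.$ For \eqref{harnack} we may assume $w>0,$ after replacing $h$ by $h+\varepsilon$ and letting $\varepsilon\to0$ at the end.

Suppose first $n\geq3$ and $p\leq n.$ Since $|D\log w|\leq|Du|/w$ and $q^*>n,$ Lemma~\ref{lemG} and the Morrey inequality give $\osc_B\log w\leq C\Theta_s(\xi;B).$ This is \eqref{harnack}.

In the remaining cases, let $n'$ be the least integer with $n'\geq\max\{3,p\}.$ Then $n'>n,$ and $(n',p)$ satisfies \eqref{H} because $n'-2\leq p.$ We regard $u$ as a $p$-harmonic map of $n'$ variables, independent of the last $n'-n$ of them. Let $B'\subset\mr^{n'}$ be a ball which projects onto $B.$ Then $\Theta_s(\xi;B')\leq C\Theta_s(\xi;B),$ and \eqref{harnack} for $B'$ implies \eqref{harnack} for $B.$\hfill$\qed$

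\begin{proof}[Proof of Corollary~\ref{crl1}]
Cover $\Omega$ by countably many balls $B$ with $2B\subset\Omega.$ For each of them, let $Z_B$ be the Borel set of those $\xi$ with $\Theta_s(\xi;B)=\infty$ for all rational $s\in(0,1).$ Suppose $Z_B$ had dimension greater than $N-2.$ By Proposition~\ref{Fr} it would carry a measure $\mu$ as in Lemma~\ref{lemA}, for some $\delta>0.$ That lemma, with a rational $s<\delta,$ would contradict the definition of $Z_B.$ Hence the union $Z$ of the sets $Z_B$ has dimension at most $N-2.$

Let $\xi\notin Z,$ and let $h=\sup_\Omega\xi\cdot u$ be attained. The set $\{x\in\Omega\colon\xi\cdot u(x)=h\}$ is non-empty and closed in $\Omega.$ By \eqref{harnack} it contains each ball $B$ of the covering which it meets, so it is open too and equals $\Omega.$
\end{proof}

\subsection{Sharpness of the exponents}

Two examples show that the exponents in the lemmas above cannot be improved. We make no such claim for \eqref{H}, \eqref{R1} or \eqref{R2}.

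\begin{example}\em
(The value $q=n-2$ is \textit{not} admissible in Lemma~\ref{lemX}.)
Let $p<n,$ $w(x)=|x|^{\frac{p-n}{p-1}}$ and $u=(w,0,\ldots,0)$ in $\mr^n\setminus\{0\}.$ For $q=n-2$ and any $\lambda,$ the field $G^q(A\ba-\lambda\bb)$ is a multiple of $x/|x|^n.$ Its divergence is zero, so \eqref{divX} fails.
\end{example}

\begin{example}\em
(The linear growth in Lemma~\ref{lemG} and the restriction $s<1$ in \eqref{mean} are \textit{optimal}.)
Let $u(x)=(x_1,0,\ldots,0),$ $B=B_1$ and $\xi_1>0.$ Then $\Theta_s(\xi;B)=1/\xi_1,$ which is not integrable with respect to $\omega.$ For $h=2\xi_1$ we have $|Du|/w\geq1/(3\xi_1)$ in $B_1.$
\end{example}

\section{Global H\"older Continuity}\label{sec5}

Throughout this section $2<p\leq n,$ the domain satisfies \eqref{thick}, and $u$ is the weak solution of \eqref{1}, extended by $g.$ Condition \eqref{thick} is invariant under translations and dilations. We shall mostly work under the normalization
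\begin{equation}\label{N}
0\in\partial\Omega,\qquad|u|\leq1\quad\text{and}\quad|g|\leq\tfrac18\quad\text{in}\ B_8,
\end{equation}
and we set
$$
U:=\big\{x\in B_4\colon\ |u(x)|>\tfrac{3}{16}\big\}\subset\Omega.
$$
The main step is the following lemma. It says that, if only a small part of $U$ lies near $\partial\Omega,$ then the supremum of most projections drops by a fixed amount.

\begin{lemma}\label{lemM}
Assume \eqref{N}, and suppose that for some $\varkappa\in[n-1-p,n-p]$ and $L_0>0,$
\begin{equation}\label{count}
\varkappa(p-2)<p+\frac{2}{n-2},\qquad\int_Ud(x)^{\varkappa-n}\;dx\leq L_0.
\end{equation}
Then for each $\varepsilon\in(0,1)$ there are a number $\delta\in(0,\frac18],$ depending only on $n,$ $N,$ $p,$ $A_\Omega,$ $\varkappa,$ $L_0$ and $\varepsilon,$ and a set $\Sigma\subset\ms$ with $\omega(\Sigma)\geq1-\varepsilon,$ which have the following property. If $\xi\in\Sigma,$ $h\geq\frac12$ and $\xi\cdot u\leq h$ in $B_8,$ then
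$$
\xi\cdot u\leq h-\delta\qquad\text{in}\ B_1.
$$
\end{lemma}

\begin{proof}
The constants below depend on the same quantities as $\delta.$ Note first that \eqref{H} holds, since
$$
(n-2)(p-2)\leq(\varkappa+p-1)(p-2)<p+2+(p-1)(p-2)\leq p^2.
$$

\smallskip

\textit{Step 1: Choice of the exponents.}
Let $\nu_*:=\min\big\{\frac{p}{p-2},\frac{n-1}{p-2},n-1\big\}>1.$ We claim that
\begin{equation}\label{nu}
\varkappa<\nu+\frac{\nu-1}{n-2}
\end{equation}
for $\nu=\nu_*.$ If $\nu_*=\frac{p}{p-2},$ this is the first condition in \eqref{count}. If $\nu_*=n-1,$ it follows from $\varkappa\leq n-p.$ In the remaining case $p>n-1,$ so that $\varkappa<1<\nu_*.$ We may thus fix $\nu\in(1,\nu_*)$ satisfying \eqref{nu}. Set
$$
m:=\frac{n-1}{\nu}\in(1,n),\qquad\gamma:=1-\frac{p-2}{m}.
$$
Since $\nu<\nu_*,$ we have $\gamma>\max\big\{0,1-\frac{p}{n-1}\big\}.$ So there is a finite $\chi>1$ with
\begin{equation}\label{chi}
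\chi\gamma>1,\qquad\frac{1}{p\chi}>\frac1p-\frac{1}{n-1}.
\end{equation}
For $s\in(0,1)$ define $\theta\in(0,1)$ by $\frac1m=\frac{1-\theta}{s}+\frac\theta n.$ As $s\to1,$
$$
\theta\to\frac{n(n-1-\nu)}{(n-1)^2}\leq\frac{n-1-\nu}{n-2}=1-\frac{\nu-1}{n-2}.
$$
In view of \eqref{nu}, we can fix $s$ so close to $1$ that
\begin{equation}\label{s}
1+s(\nu-\theta)\geq\varkappa.
\end{equation}

\smallskip

\textit{Step 2: Choice of the directions.}
Take a Whitney covering of $\Omega$ by balls $B^i=B_{r_i}(x_i),$ with $r_i=d(x_i)/8,$ such that the overlap of the balls $2B^i$ is bounded in terms of $n.$ Let $\mathcal{I}$ be the set of those $i$ for which $B^i$ contains a point $y_i\in B_2$ with $|u(y_i)|>\frac14.$

For $i\in\mathcal{I}$ we have $7r_i\leq d(y_i)\leq2,$ so $r_i<1$ and $4B^i\subset\Omega\cap B_4.$ By Proposition~\ref{Uh}, $|Du|\leq C/r_i$ in $2B^i.$ Therefore $U\cap2B^i$ contains a ball of radius $cr_i$ around $y_i.$ Since $d$ is comparable to $r_i$ on $2B^i,$ we get from \eqref{count} that
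$$
\sum_{i\in\mathcal{I}}r_i^\varkappa\leq C\int_Ud^{\varkappa-n}\;dx\leq C.
$$
The set $\mathcal{I}$ does not depend on $\xi.$ By \eqref{mean} and the Chebyshev inequality, there is a set $\Sigma$ with $\omega(\Sigma)\geq1-\varepsilon$ such that
\begin{equation}\label{Sigma}
\sum_{i\in\mathcal{I}}r_i^\varkappa\,\Theta_s(\xi;B^i)^s\leq C\qquad\forall\xi\in\Sigma.
\end{equation}

Fix $\xi\in\Sigma$ and $h$ as in the statement. Increasing $h$ by an arbitrarily small amount, we may assume $w:=h-\xi\cdot u>0$ in $B_8.$ For $0<k\leq\frac14$ we set
$$
z_k:=(k-w)_+,\qquad\Omega_k:=\{x\in B_2\colon\ w(x)<k\}.
$$
On $\Omega_k$ we have $|u|>\frac14.$ Thus $\Omega_k\subset\Omega,$ and $\Omega_k$ is covered by the balls $B^i,$ $i\in\mathcal{I}.$ By Lemma~\ref{lemT}, $\eta z_k\in W^{1,p}_0(\Omega)$ for every Lipschitz function $\eta$ with compact support in $B_8.$ In particular, the Poincar\'e inequality of Proposition~\ref{HP} applies in $B_\rho,$ $\rho\leq2,$ to the functions $z_k$ and to their linear combinations.

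\smallskip

\textit{Step 3: The weight.}
In $\Omega\cap B_8$ define
$$
W:=\min\Big\{\frac{|Du|}{w},\,K_\xi\Big\}.
$$
We bound $W$ in $L^s(B^i)$ by the definition of $\Theta_s,$ and in $L^n(B^i)$ by Lemma~\ref{lemG}. Interpolation gives
$$
\left(\frac{1}{|B^i|}\int_{B^i}W^m\;dx\right)^{1/m}\leq C\,r_i^{-\theta}\,\Theta_s(\xi;B^i),\qquad i\in\mathcal{I}.
$$
Consider, for $r\in(1,2),$ the norm on spheres
$$
\mathcal{W}(r):=\left(\int_{S_r\cap\Omega_{1/4}}W^m\;d\mathcal{H}^{n-1}\right)^{1/m}.
$$
The radii $r$ for which $S_r$ meets $B^i$ lie in an interval of length $2r_i.$ Since $s/m<1,$ subadditivity and the H\"older inequality yield
\begin{align}\label{W}
\int_1^2\mathcal{W}(r)^s\;dr&\leq\sum_{i\in\mathcal{I}}\int_1^2\left(\int_{S_r\cap B^i}W^m\;d\mathcal{H}^{n-1}\right)^{s/m}dr\\
\nonumber
&\leq\sum_{i\in\mathcal{I}}(2r_i)^{1-s/m}\left(\int_{B^i}W^m\;dx\right)^{s/m}\\
\nonumber
&\leq C\sum_{i\in\mathcal{I}}r_i^{1+s(\nu-\theta)}\,\Theta_s(\xi;B^i)^s\leq C.
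\end{align}
The last bound comes from \eqref{s} and \eqref{Sigma}.

\smallskip

\textit{Step 4: The energy on level sets.}
Put
$$
J(k,\rho):=k^{-p}\int_{B_\rho}|Dz_k|^p\;dx.
$$
Let $1\leq\rho<\rho'\leq2,$ and let $F\subset(\rho,\rho')$ have measure at least $(\rho'-\rho)/2.$ We claim that
\begin{equation}\label{J}
J(k,\rho)\leq\frac{C}{(\rho'-\rho)^{\kappa}}\,\sup_{r\in F}\,\mathcal{H}^{n-1}(\Omega_k\cap S_r)^\gamma,\qquad\kappa:=p-1+\frac{p-2}{s}.
\end{equation}

By \eqref{W} there is a set $E\subset F$ with $|E|\geq(\rho'-\rho)/4$ on which $\mathcal{W}(r)^s\leq C/(\rho'-\rho).$ Following \cite{BS}, we let the cut-off function vary only on these good spheres, and set
$$
\eta(x):=\frac{|E\cap(|x|,\infty)|}{|E|}.
$$
Then $\eta=1$ in $B_\rho$ and $\eta=0$ outside $B_{\rho'}.$ Almost everywhere, $|D\eta(x)|$ equals $1/|E|\geq1$ if $|x|\in E$ and vanishes otherwise. Testing \eqref{weak} with $\eta^pz_k\xi,$ we obtain
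\begin{equation}\label{test}
\int_{\Omega_k}\eta^p|Du|^{p-2}|Dw|^2\;dx\leq pk\int_{\Omega_k}\eta^{p-1}|Du|^{p-2}|Dw||D\eta|\;dx.
\end{equation}
Let $T:=\{x\in\Omega_k\colon\eta|Dw|<2pk|D\eta|\}.$ The contribution of $\Omega_k\setminus T$ to the right-hand side is at most one half of the left-hand side. On $T$ we have $\eta|Du|\leq2pkK_\xi|D\eta|.$ There we also have $\eta|Du|\leq k|Du|/w$ and $|D\eta|\geq1.$ Hence
$$
\eta|Du|\leq2pk\,W|D\eta|\qquad\text{a.e. on}\ T.
$$
Using $|Du|\geq|Dw|$ on the left-hand side of \eqref{test}, and then the H\"older inequality on each sphere, we arrive at
$$
J(k,\rho)\leq C\int_{\Omega_k}W^{p-2}|D\eta|^p\;dx\leq\frac{C}{|E|^p}\int_E\mathcal{W}(r)^{p-2}\,\mathcal{H}^{n-1}(\Omega_k\cap S_r)^\gamma\;dr.
$$
This proves \eqref{J}.

\smallskip

\textit{Step 5: The energy is small at a low level.}
With $F=(\frac74,2),$ inequality \eqref{J} gives $J(k,\frac74)\leq C$ for all $k\leq\frac14.$ Let $t_j:=2^{-j-2}$ and, for an integer $l\geq1,$
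$$
v:=\sum_{j=0}^{l-1}\frac{z_{t_j}-z_{t_{j+1}}}{t_j}.
$$
The gradient of the $j$-th term vanishes a.e. outside $\{t_{j+1}<w<t_j\},$ and these sets are disjoint. Moreover, $v=l/2$ on $\Omega_{t_l}.$ By the Poincar\'e inequality,
$$
(l/2)^p\,|\Omega_{t_l}\cap B_{7/4}|\leq C\int_{B_{7/4}}|Dv|^p\;dx\leq C\sum_{j=0}^{l-1}J(t_j,\tfrac74)\leq Cl.
$$
It follows that $\mathcal{H}^{n-1}(\Omega_{t_l}\cap S_r)\leq Cl^{1-p}$ for at least one half of the radii $r\in(\frac32,\frac74).$ A second application of \eqref{J} gives
\begin{equation}\label{small}
J(t_l,\tfrac32)\leq Cl^{-(p-1)\gamma}.
\end{equation}

\smallskip

\textit{Step 6: Iteration.}
Set $k_i:=\frac{t_l}{2}(1+2^{-i}),$ $\rho_i:=1+2^{-i-1}$ and $Y_i:=J(k_i,\rho_i).$ By the Poincar\'e and Chebyshev inequalities, for at least one half of the radii $r\in(\rho_{i+1},\rho_i)$ we have $z_{k_i}\in W^{1,p}(S_r)$ and
$$
\int_{S_r}\big(|Dz_{k_i}|^p+z_{k_i}^p\big)\;d\mathcal{H}^{n-1}\leq C2^ik_i^pY_i.
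$$
By \eqref{chi}, $W^{1,p}(S_r)$ embeds into $L^{p\chi}(S_r),$ uniformly in $r\in(1,2).$ Since $z_{k_i}\geq2^{-i-2}k_i$ on $\Omega_{k_{i+1}},$ we get for these radii
$$
\mathcal{H}^{n-1}(\Omega_{k_{i+1}}\cap S_r)\leq C\big(2^{(p+1)i}Y_i\big)^\chi.
$$
Now \eqref{J} gives $Y_{i+1}\leq Cb^iY_i^{\chi\gamma},$ where $C$ and $b$ do not depend on $l,$ and $\chi\gamma>1.$ Thanks to \eqref{small}, we can fix $l$ so large that Proposition~\ref{Fast} applies. Then $J(t_l/2,1)\leq2^pY_i\to0,$ and the Poincar\'e inequality shows that $z_{t_l/2}=0$ a.e. in $B_1.$ As $w$ is continuous in $\Omega$ and $w\geq\frac38$ in $B_1\setminus\Omega,$ we have $w\geq t_l/2$ everywhere in $B_1.$ The lemma holds with $\delta=t_l/2.$
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

We check \eqref{count} and then apply Lemma~\ref{lemM} on successive scales.

\smallskip

\textit{Step 1: Under \eqref{N}, condition \eqref{count} holds with $\varkappa=n-p$ and $L_0=L_0(n,p,A_\Omega).$}
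The first inequality in \eqref{count} is \eqref{R1}. Let $z:=(|u|-\frac18)_+,$ and let $\eta\in C^\infty_0(B_8)$ satisfy $0\leq\eta\leq1$ and $\eta=1$ in $B_4.$ We test \eqref{weak} with $\eta^p\Phi_{1/8}(u).$ By \eqref{Phi} and $|u|\leq1,$
$$
\int\eta^pz|Du|^p\;dx\leq p\int\eta^{p-1}z|Du|^{p-1}|D\eta|\;dx,
$$
whence $\int\eta^pz|Du|^p\,dx\leq C.$ The function $\eta z^2$ belongs to $W^{1,p}_0(\Omega)$ by Lemma~\ref{lemT}, and $|D(\eta z^2)|^p\leq C(\eta^pz|Du|^p+|D\eta|^p).$ Since $z>\frac1{16}$ on $U,$ the Hardy inequality gives $\int_Ud^{-p}\,dx\leq C.$

\smallskip

\textit{Step 2: Decay at a boundary point.}
Let $x_0\in\partial\Omega.$ After translations in $\mr^n$ and $\mr^N$ we may suppose $x_0=0$ and $g(0)=0.$ Let $[g]$ be the H\"older seminorm of $g,$ set $M(R):=\sup_{B_R}|u|,$ and let $R_0:=1.$ We claim that
\begin{equation}\label{decay}
M(\tau R)\leq\tfrac34M(R)+6[g]R^\beta\qquad\forall R\leq R_0,
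\end{equation}
with some $\tau=\tau(n,N,p,A_\Omega)\in(0,1).$

Put $M:=M(R)+8[g]R^\beta,$ which we may assume positive, and $R_j:=8^{-j}R.$ For each $j\geq0,$ the map $x\mapsto u(R_{j+1}x)/M$ solves a rescaled problem \eqref{1} which satisfies \eqref{N}. Consider the continuous functions
$$
h_j(\xi):=\max\Big\{\frac12,\ \frac1M\sup_{B_{R_j}}\xi\cdot u\Big\},\qquad\xi\in\ms.
$$
They satisfy $\frac12\leq h_{j+1}\leq h_j\leq1.$ Let $2\varepsilon$ be the $\omega$-measure of a cap $\{\xi\colon\xi\cdot e\geq\frac56\},$ $e\in\ms,$ and let $\delta$ be the number given by Lemma~\ref{lemM} for this $\varepsilon.$

Suppose $M(R_j)>\frac34M.$ Then $h_j\geq\frac58$ on such a cap. The set $\Sigma$ of Lemma~\ref{lemM} for the $j$-th rescaled problem meets the cap in a set of measure at least $\varepsilon,$ and there
$$
h_{j+1}\leq\max\{\tfrac12,h_j-\delta\}=h_j-\delta.
$$
Consequently
$$
\int_{\ms}h_{j+1}\;d\omega\leq\int_{\ms}h_j\;d\omega-\varepsilon\delta.
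$$
This can happen for at most $1/(2\varepsilon\delta)$ values of $j.$ As $M(R_j)$ is non-increasing in $j,$ we have $M(R_{j_0})\leq\frac34M$ for an integer $j_0>1/(2\varepsilon\delta).$ This is \eqref{decay} with $\tau=8^{-j_0}.$

\smallskip

\textit{Step 3: Conclusion.}
Choose $\alpha\in(0,\beta)$ with $\tau^\alpha\geq\frac78.$ By \eqref{decay} and induction,
$$
M(\tau^jR_0)\leq\big(M(R_0)+48[g]R_0^\beta\big)\tau^{j\alpha}\qquad\forall j\geq0.
$$
Together with the bound $\sup|u|\leq\sup|g|$ from Lemma~\ref{lemT}, this gives
\begin{equation}\label{bdry}
|u(x)-g(x_0)|\leq H|x-x_0|^\alpha\qquad\forall x\in\mr^n,\ \forall x_0\in\partial\Omega,
\end{equation}
with $H=C\|g\|_{C^{0,\beta}(\mr^n)}.$

Let $x,y\in\overline\Omega,$ and pick $x_0\in\partial\Omega$ with $|x-x_0|=d(x).$ If $|x-y|\geq d(x)/2,$ then $|x-x_0|\leq2|x-y|$ and $|y-x_0|\leq3|x-y|,$ and \eqref{holder} follows from \eqref{bdry}. If $|x-y|<d(x)/2,$ then \eqref{bdry} bounds the oscillation of $u$ over $B_{d(x)}(x)$ by $CHd(x)^\alpha.$ Proposition~\ref{Uh} then gives
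$$
|u(x)-u(y)|\leq CHd(x)^{\alpha-1}|x-y|\leq CH|x-y|^\alpha.
$$
The proof of Theorem~\ref{thm2} is complete.\hfill$\qed$

\subsection{Proof of Theorem~\ref{thm3}}

A bounded Lipschitz domain satisfies \eqref{thick}. Further, there are $R_0>0$ and $L>0$ such that, in each ball of radius $R_0$ centered on $\partial\Omega$ and after a rotation, $\Omega$ coincides with the region above the graph of an $L$-Lipschitz function. The gain over Theorem~\ref{thm2} comes from the next lemma, which we prove by the translation argument of Savar\'e \cite{Sa}.

\begin{lemma}\label{lemL}
Assume \eqref{N} and $|Dg|\leq1$ in $B_8.$ Suppose that $\Omega\cap B_8=\{x\in B_8\colon x_n>\phi(x')\},$ where $\phi$ is $L$-Lipschitz on $\mr^{n-1}.$ Then
$$
\int_Ud(x)^{\varkappa-n}\;dx\leq C(n,p,L,\varkappa)\qquad\forall\varkappa>n-1-p.
$$
\end{lemma}

\begin{proof}
Testing \eqref{weak} with $\eta^p(u-g)$ for a cut-off function $\eta\in C^\infty_0(B_8),$ we get $\int_{B_7}|Du|^p\,dx\leq C.$

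Let $\varrho(x):=x_n-\phi(x')$ and $0<t<1.$ Set $\Gamma_t:=\{0<\varrho<t\}$ and
$$
u_t(x):=u(x-te_n),\qquad g_t(x):=g(x-te_n),\qquad\zeta:=\min\big\{1,(1-\varrho/t)_+\big\}.
$$
Take now $\eta\in C^\infty_0(B_6)$ with $0\leq\eta\leq1$ and $\eta=1$ in $B_5.$ The map
$$
\varphi:=\eta\big(u_t-u-\zeta(g_t-g)\big)
$$
lies in $W^{1,p}(\mr^n;\mr^N)$ and vanishes on $\{\varrho\leq0\}.$ Hence $\varphi\in W^{1,p}_0(\Omega;\mr^N).$ We have $\|u_t-u\|_{L^p(B_6)}\leq Ct$ and $|g_t-g|\leq t$ in $B_6.$ In $\Omega\cap B_6,$ the gradient of $\zeta(g_t-g)$ is bounded by $C$ and vanishes a.e. outside $\Gamma_t.$ So \eqref{weak} gives
\begin{equation}\label{sav1}
\int_\Omega\eta|Du|^{p-2}Du:(Du-Du_t)\;dx\leq Ct+C\int_{\Gamma_t}\eta|Du|^{p-1}\;dx.
\end{equation}
Since $|Du|=|Dg|\leq1$ a.e. in $B_8\cap\{\varrho<0\},$ a change of variables shows that
\begin{equation}\label{sav2}
\int_\Omega\eta|Du_t|^p\;dx=\int_{\{\varrho>-t\}}\eta(x+te_n)|Du|^p\;dx\leq\int_\Omega\eta|Du|^p\;dx+Ct.
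\end{equation}
As $p\geq2,$ uniform convexity provides a constant $c=c(p)>0$ such that
$$
c|Du_t-Du|^p\leq|Du_t|^p-|Du|^p+p|Du|^{p-2}Du:(Du-Du_t).
$$
We multiply by $\eta,$ integrate over $\Omega$ and use \eqref{sav1} and \eqref{sav2}. On $\Gamma_t\cap B_6$ we have $u_t=g_t,$ and so $|Du_t|\leq1.$ Since $|\Gamma_t\cap B_6|\leq Ct,$ the Young inequality leads to
$$
\int_{\Gamma_t}\eta|Du|^p\;dx\leq Ct.
$$
Integration along vertical segments starting from the graph now gives
$$
\int_{\Gamma_t\cap B_4}|u-g|^p\;dx\leq t^p\int_{\Gamma_t\cap B_5}|Du-Dg|^p\;dx\leq Ct^{p+1}.
$$
On $U$ we have $|u-g|\geq\frac1{16},$ $\varrho\leq(1+L)d$ and $d\leq4.$ Therefore $|U\cap\{d<t\}|\leq Ct^{p+1}$ for all $t>0.$ The claim follows because $n-\varkappa<p+1.$
\end{proof}

By \eqref{R2}, we can fix $\varkappa\in(n-1-p,n-p]$ which satisfies the first inequality in \eqref{count}. We repeat Step~2 of the proof of Theorem~\ref{thm2} with the present $R_0,$ with $\beta=1$ and with $[g]:=\|Dg\|_{L^\infty(\mr^n)}.$ The rescaled data $g(R_{j+1}x)/M$ have gradient bounded by $R[g]/M\leq1,$ and the constant $L$ is unchanged by dilations. So Lemma~\ref{lemL} gives \eqref{count} for all the rescaled problems, with one and the same $L_0.$ We obtain \eqref{decay} with $\tau$ depending only on $n,$ $N,$ $p$ and $\Omega,$ and Step~3 applies as it stands.\hfill$\qed$

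\end{document}
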